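\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cY}{\mathcal Y}
\newcommand{\mer}{\mathsf m}\newcommand{\lon}{\mathsf l}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Real}{\operatorname{Re}}\newcommand{\Imag}{\operatorname{Im}}

\begin{document}
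\title[Dehn surgery and special Lagrangian cones]{Dehn surgery and the links of special Lagrangian cones in $\C^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Calibrated geometry, isolated singularities, minimal submanifolds, Dehn surgery}

\begin{abstract}
We prove that every closed connected orientable $3$-manifold admits infinitely many noncongruent special Legendrian immersions into $\Sph^7$. Orientability is therefore the only topological restriction on the immersed link of a special Lagrangian cone in $\C^4$. In particular every such manifold is an immersed minimal submanifold of the round $7$-sphere and an immersed minimal Lagrangian submanifold of $\mathbb{CP}^3$.

The immersions are obtained by gluing many copies of four explicit special Legendrians along circles. The circles are placed by a variational problem of Coulomb type, and the gluing carries out a prescribed Dehn surgery.
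\end{abstract}
\maketitle

\section{Introduction}

A special Lagrangian (SL) submanifold of a Calabi--Yau manifold is one calibrated by the real part of the holomorphic volume form \cite{HL}. Families of SL submanifolds can degenerate, and the resulting singularities are modelled on SL cones in $\C^n$ \cite{J2}. The link of such a cone is a \emph{special Legendrian} submanifold of $\Sph^{2n-1}$. A basic question about these singularities is which closed manifolds occur as links.

\subsubsection*{Known links}
Symmetry reduction and integrable systems give many examples with simple topology \cite{HL,Ha,J1,CM,CLU}. For $n=3$, Haskins and Kapouleas constructed immersed links of every odd genus and of genus $4$ by gluing \cite{HK1}. Heller, Ouyang and Pedit recently found embedded links of arbitrarily large genus \cite{HOP}.

For $n\ge4$, Haskins and Kapouleas used twisted products to obtain infinitely many topological types, all of the form $S^1\times\Sigma$ \cite{HK3}. They announced non-product examples in \cite{HK2}. In $\C^4$, complex Lagrangian cones give circle bundles over surfaces; see \cite{Lo} for examples in $\Sph^7$. A non-flat cone in $\C^5$ with link $S^4$ was found in \cite{BOS}.

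In each of these constructions the method dictates the topology. Here we prescribe the topology, and answer the question completely for immersed links in $\C^4$.

\begin{thmA}
A closed connected $3$-manifold $N$ admits a special Legendrian immersion into $\Sph^7$ if and only if it is orientable. If $N$ is orientable, there are such immersions of arbitrarily large volume which are injective outside a set of measure zero.
\end{thmA}

\begin{thmB}
Let $N$ and $N'$ be closed connected orientable $3$-manifolds.
\begin{itemize}
\item[(i)] $N$ admits a minimal, indeed associative, immersion into the round $\Sph^7$, and a minimal Lagrangian immersion into $\mathbb{CP}^3$.
\item[(ii)] For every $k\ge0$, $N\times T^k$ is the immersed link of an SL cone in $\C^{4+k}$. The same holds for $N\times N'\times T^{k+1}$ in $\C^{8+k}$.
\end{itemize}
\end{thmB}

Part (i) is a three-dimensional counterpart, for immersions, of Lawson's theorem that every closed orientable surface is minimal in $\Sph^3$ \cite{Ls}. We do not prove that the links are embedded, so the cones are almost regular in the terminology of \cite{HK3}. We also do not classify links in higher dimensions.

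\subsubsection*{Gluing along circles}
The main obstacle to controlling topology is the torque, a homological invariant that vanishes on every separating hypersurface \cite[\S8]{HK3}. A small Lawlor neck \cite{La} at a point carries nonzero torque. It therefore cannot separate, and gluing with such necks creates unwanted handles.

We use instead a circle of two-dimensional Lawlor necks, along a curve on which every traceless Hermitian form has mean zero. Such a neck can have zero torque, so blocks can be assembled in a tree. Attaching $S^2\times S^1$ along $\{\mathrm{pt}\}\times S^1$ does not change the topology. Attaching $S^3$ along an unknot performs an integral Dehn surgery.

\subsubsection*{Balancing}
The sizes and positions of the necks are not free: they must form a critical point of an energy of charged curves. We obtain small necks by attaching many topologically trivial blocks to a single block. This produces a resonance, at a neck size exponentially small in the number of blocks.

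We cannot prescribe the positions. Instead we trap a cloud of weaker necks in a potential well, and show that a large enough cloud in equilibrium contains a surgery link for $N$. We then do surgery on that sublink and fill the other curves trivially.

\subsubsection*{Relation with work of other authors}
Matching necks to logarithmically singular Jacobi fields, with the neck size fixed by the number of necks, comes from the doubling constructions of Kapouleas--Yang \cite{KY} and Kapouleas \cite{Ka}. Chu and Stern \cite{ChS} observed that the matching conditions for doublings are the gradient of a Coulomb energy with a logarithmic self-interaction. Our energy \ref{E:energy} is an analogue of theirs for curves.

Separating charges by superharmonicity is a familiar device for Coulomb gases, usually attributed to Lieb. Ellipsoidal measures like the one in Lemma \ref{L:cloud} appear in \cite{CS}. Lemma \ref{L:helix} uses the idea behind Turaev's shadows \cite{Tu}, and the action in \ref{E:dS} is a Legendrian form of Solomon's functional \cite{So}.

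\subsection*{Organisation of the paper}
Section \ref{S:basic} recalls basic facts. Section \ref{S:blocks} describes the building blocks and their spectra. Section \ref{S:curves} studies equilibria of charged curves in one block. Section \ref{S:tree} designs a tree of blocks with the topology of $N$. Section \ref{S:balance} solves the balancing equations. Section \ref{S:glue} carries out the gluing and proves Theorems A and B.

\subsection*{Notation and conventions}
The construction depends on a large parameter $\Lambda$, and we set
\[
\eps=e^{-\Lambda},\qquad L=(\log\Lambda)^2,\qquad \tau=e^{-L}.
\]
Positive constants $c,C$ may depend on $N$ but not on $\Lambda$. We write $f\asymp g$ if $cg\le f\le Cg$, and $f\prec g$ if $|f|\le\Lambda^Cg$. A quantity is \emph{negligible} if it is $O(\Lambda^{-k})$ for every $k$; for example $\tau$ is negligible. Integrals over curves are taken with respect to arclength.

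\section{Special Legendrian submanifolds of $\Sph^7$}\label{S:basic}

Let $\omega$ and $\Omega$ be the standard K\"ahler and holomorphic volume forms of $\C^4$. On $\Sph^7$ put $\eta=\frac12\sum(x_jdy_j-y_jdx_j)$ and $\Upsilon=\iota_{\partial_r}\Omega$. On an oriented immersed Legendrian $M$ we have $\Upsilon|_M=e^{i\theta}dv_M$, and $M$ is special Legendrian if $\theta=0$.

A Legendrian variation with velocity $Z$ has \emph{Hamiltonian} $v=\eta(Z)$. If $Z$ is normal then $\dot\theta=(\Delta+8)v$. A neighbourhood of $M$ is modelled on the $1$-jet bundle of $M$ with its standard contact form, and $M_w$ denotes the graph of the $1$-jet of a small function $w$. Since $d\Upsilon=4\Omega$, the \emph{action} $S(M)=\int_M\Real\Upsilon$ of a closed Legendrian satisfies
\begin{equation}\label{E:dS}
\dot S=-8\int_Mv\sin\theta\,dv_M .
\end{equation}

Let $X$ be a closed special Legendrian and let $\cJ_X=\ker(\Delta+8)$. This space contains the Hamiltonians of $\mathfrak{su}(4)$, which are the traceless Hermitian forms. Let $G=G_X$ be the kernel of $2\pi(-\Delta-8)^{-1}$ on $\cJ_X^\perp$, extended by zero on $\cJ_X$. It is bounded below. The potential of a density $a$ on a curve is asymptotic to $a\log(1/\mathrm{dist})$ near the curve.

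Put $G^s=e^{s\Delta}G$. If $p_s$ is the heat kernel and $\Pi$ is the projection onto $\cJ_X$, then
\begin{equation}\label{E:heat}
\partial_s(e^{8s}G^s)=-2\pi e^{8s}(p_s-\Pi).
\end{equation}
We write $G^s\sigma$ for the potential of a measure $\sigma$, and $G^s(\sigma,\sigma')$ for the mutual energy of two measures.

\section{The building blocks}\label{S:blocks}

\subsection*{Blocks and necks}
For $(q,p)=(2,1)$, $(3,1)$ or $(3,2)$ put $\alpha=(q-p)/2$. Let $\Sigma_{q,p}$ be parametrised, for $0\le t\le2\pi$, by
\[
\Bigl(x_0e^{-iqt},\ \tfrac r{\sqrt2}e^{i(\alpha t+\phi)},\ \tfrac r{\sqrt2}e^{i(\alpha t-\phi)},\ xe^{ipt}\Bigr),
\]
where $x_0>0$, $x_0^2+r^2+x^2=1$ and $qx_0^2=\alpha r^2+px^2$. These are standard minimal Legendrians swept out by a real quadric \cite{J1}. Each is the mapping torus of a rotation of $S^2$, so is diffeomorphic to $S^2\times S^1$. The block $\Sigma_{3,1}$ is the homogeneous $(1,3)$-twisted product of \cite{HK3}, with metric $3dt^2+\frac34g_{\Sph^2}$. Our fourth block is the totally geodesic $\Sph^3$.

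Let $\Sym(\Sigma_{q,p})\subset\mathrm U(4)$ be generated by the translations of $t$ and $\phi$, the reflections $x\mapsto-x$ and $\phi\mapsto-\phi$ and, for $\Sigma_{3,1}$, the rotations of $\Sph^2$. Let $\Sym(\Sph^3)=\mathrm{SO}(4)$.

For $K\in\Z^4$ with sum zero let $\gamma_K(t)=\frac12(e^{iK_1t},\dots,e^{iK_4t})$. If $K=(-q,\alpha+j,\alpha-j,p)$, this is the section $\{x=\frac12,\ \phi=jt\}$ of $\Sigma_{q,p}\to S^1$. If the entries of $K$ come in opposite pairs, then $\gamma_K$ lies in the copy of $\Sph^3$ on which opposite coordinates are conjugate. After permuting coordinates we obtain three \emph{standard pairs} of blocks $X^\pm$ through a common curve $\gamma=\gamma_K$:
\[
\begin{array}{c|c|c|c|c}
\text{type}&K&X^+&X^-&|K_i-K_j|\\\hline
A&(-3,0,1,2)&\Sigma_{3,2}\ (j=\frac12)&\Sigma_{3,1}\ (j=1)&1,2,3,4,5\\
B&(-2,-1,1,2)&\Sph^3&\Sigma_{2,1}\ (j=\frac32)&1,2,3,4\\
C&(-3,-1,1,3)&\Sph^3&\Sigma_{3,1}\ (j=2)&2,4,6
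\end{array}
\]
In type $C$ the curve is a $(1,3)$ torus knot in $\Sph^3$, hence an unknot.

Both blocks of a pair are invariant under the circle $e^{iKt}$. At $\gamma(0)$ the tangent space to the cone over a block is $i\mathfrak t\oplus\mathfrak t^\perp$, where $\mathfrak t\subset\R^4$ is the plane of its diagonal symmetries. So every block is special Legendrian for a suitable orientation. The two planes $\mathfrak t$ of a pair meet in $\R K$, so the two blocks meet cleanly along $\gamma$.

Let $\cK$ be the space of real trigonometric polynomials on $\gamma$ with the frequencies in the last column. It is exactly the space of restrictions of traceless Hermitian forms. Note that \emph{the constants are orthogonal to $\cK$}.

\subsection*{Spectra of the blocks}

\begin{lemma}[Jacobi fields]\label{L:jacobi}
For every block $X$, the space $\cJ_X$ consists of restrictions of traceless Hermitian forms. If $X,X'$ form a standard pair, in either order, then restriction $\cJ_X\to\cK$ is onto. Its kernel consists of the Hamiltonians of the Lie algebra of $\Sym(X')$.
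\end{lemma}

\begin{proof}
The first statement is clear for $\Sph^3$. On $\Sigma_{q,p}$ put $H=q^2x_0^2+\alpha^2r^2+p^2x^2$. The functions $x_0^2$, $r^2$ and $H$ are affine in $x^2$, and the metric is
\[
\frac{H\,dx^2}{(q+\alpha)^2x_0^2r^2}+r^2d\phi^2+H\,dt^2 .
\]
So $H(\Delta+8)$ acts on $\psi(x)e^{i(kt+\mu\phi)}$, where $\mu\in\Z$ and $k\in\Z+\mu\alpha$, as $D_\mu-k^2$ with
\[
D_\mu\psi=(q+\alpha)^2x_0(x_0r^2\psi')'+(8-\mu^2r^{-2})H\psi .
\]
The eigenvalues $\beta_{\mu,0}>\beta_{\mu,1}>\cdots$ of $D_\mu$ are simple and strictly decreasing in $|\mu|$. The $i$th eigenfunction has $i$ interior zeros. Hermitian forms supply the eigenfunctions $x_0x$, $x^2-\frac14$, $x_0r$, $xr$ and $r^2$, which give in turn
\[
\beta_{0,1}=(q+p)^2,\quad\beta_{0,2}=0,\quad\beta_{1,0}=(q+\alpha)^2,\quad\beta_{1,1}=(p-\alpha)^2,\quad\beta_{2,0}=0 .
\]
By monotonicity every other eigenvalue is negative, except $\beta_{0,0}$.

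Since $x_0^2-\frac14\in\cJ_X$ we have $D_0x_0^2=2H$. Hence $\beta_{0,0}\le\max2H/x_0^2=2q(q+p)$. In our three cases this bound is $12$, $24$ and $30$. Therefore $(q+p)^2<\beta_{0,0}<(q+p+1)^2$, and $\beta_{0,0}$ is not the square of an integer. This proves the first statement.

The elements of $\mathfrak{su}(4)$ whose Hamiltonians vanish on $\gamma$ form a space of dimension $15-\dim\cK$, which is $5$, $7$ and $9$ in the three types. This space contains the symmetry algebras of both blocks, and these meet in $\R K$. Their sum has dimension $2+4-1$, $6+2-1$ and $6+4-1$ respectively, so it is the whole space. The Hamiltonians of $\Sym(X)$ vanish on $X$, and the lemma follows.
\end{proof}

The next lemma provides the resonance that fixes the size of the necks. The torus $\{x=\frac12\}\subset\Sigma_{3,2}$ is foliated by translates of the type $A$ curve. They are indexed by $\vartheta=\phi-t/2\in\R/2\pi\Z$.

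\begin{lemma}\label{L:centre}
Let $X=\Sigma_{3,2}$ and let $K$ be of type $A$.
\begin{itemize}
\item[(i)] $-\Delta-8$ is positive definite on functions whose frequencies under $e^{iKt}$ are at least $6$ in absolute value.
\item[(ii)] The measure with density $1+\cos\vartheta$ on $\{x=\frac12\}$ has negative energy.
\end{itemize}
\end{lemma}

\begin{proof}
The mode $(k,\mu)$ has frequency $k+\mu/2$, and the operator is positive on it unless $k^2\le\beta_{\mu,0}$. The exceptions are $\mu=0$, $|k|\le5$; $|\mu|=1$, $|k|\le\frac72$; and $|\mu|=2$, $k=0$. This gives (i).

The potential of the uniform measure on the torus is a multiple of $x^2-\frac14$ on each side of the torus. So that measure has energy zero.

On the mode $e^{i\vartheta}$ the quadratic form of $-\Delta-8$ is nondegenerate of index $2$, because $\beta_{1,1}>\frac14>\beta_{1,2}$. It is positive on the functions vanishing at $x=\pm\frac12$, since these points bound the nodal domains of $x^2-\frac14$. It is therefore negative definite on the orthogonal complement of those functions with respect to the form. This complement has dimension $2$ and contains the potential of the density $e^{i\vartheta}$. This gives (ii).
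\end{proof}

\section{Equilibria of charged curves}\label{S:curves}

\subsection*{Like charges do not cross}
Let $X$ be $\Sph^3$ or $\Sigma_{3,1}$. Averaging a measure over Brownian motion in $\Sym(X)$ applies $e^{s\Delta}$ to it. By \ref{E:heat}, for small $0\le s'\le s$,
\[
G^{s'}-G^{s'+s}\ge2\pi\int_{s'}^{s'+s}p_u\,du-Cs .
\]
Suppose that $n$ of our curves in $X$ carry densities between $c$ and $C$, and that two of them come within distance $\sqrt s$. Integrating the last inequality shows that one of the two can be moved, by an element of the identity component of $\Sym(X)$, so that the $G^{s'}$-energy drops by at least
\begin{equation}\label{E:gain}
c\sqrt s-Cns .
\end{equation}

As a first application, let $I(g)$ be the mutual $G$-energy in $\Sigma_{3,1}$ of unit densities on the type $A$ curve and on the image of the type $C$ curve under $g$. Here $g$ ranges over the identity component of $\Sym(\Sigma_{3,1})$. By \ref{E:gain} the two curves are disjoint at every minimum of $I$. Fix a component $U_I$ of $\{I<\min I+\delta\}$ that contains a minimum. We take $\delta>0$ so small that the curves are disjoint on $\overline U_I$.

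\subsection*{A potential well}
In $\Sigma_{3,1}$ let $\gamma=\{x=\frac12,\ \phi=t\}$, and let $\gamma_0$ be its reflection in $\{x=0\}$. For $y=(\xi,c)\in\C\times\R$ let $\gamma_y$ be the image of $\gamma_0$ under the rotation of $\Sph^2$ with rotation vector $(2\xi/\sqrt3,\sqrt{7/3}\,c)$. Put $\vartheta=\phi-t$, so that $|d\vartheta|^2=\frac73$ on $\gamma_0$. In the orthonormal normal frame given by $\vartheta$ and the colatitude, the displacement of $\gamma_y$ is, to first order,
\[
\delta_y(t)=(X,Y)=\bigl(c+\kappa\Real(\xi e^{-it}),\ \Imag(\xi e^{-it})\bigr),\qquad\kappa=\sqrt{2/7}.
\]

\begin{lemma}[The well]\label{L:well}
Let $P(y)$ be the mean over $\gamma_y$ of the potential of the unit density on $\gamma$. Then
\[
P(y)=P_0+\tfrac12\avg_t(AX^2+BY^2)+O(|y|^3),\qquad P_0<0,\quad0<A<B .
\]
\end{lemma}

\begin{proof}
On $\{x=-\frac12\}$ the potential is a positive multiple of $\sum_{\mu\ge1}g_\mu\cos\mu\vartheta$. The term $\mu=0$ vanishes as in Lemma \ref{L:centre}. Expansion in spherical harmonics gives
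\[
g_\mu=\sum_{l\ge\mu}\frac{(-1)^{l+\mu}w_{l\mu}}{l(l+1)-6+\mu^2/4},
\]
where $w_{l\mu}=4\pi|Y_{l\mu}|^2$ at colatitude $\arccos(1/\sqrt3)$. In particular $w_{11}=1$, $w_{21}=\frac53$ and $w_{22}=\frac56$.

In the Mercator coordinate $u$ on $\Sph^2$, the number $g_\mu$ is twice the Green's function of
\[
-\partial_u^2+\mu^2+(\mu^2/4-6)\operatorname{sech}^2u
\]
at two points a distance $\log(2+\sqrt3)$ apart. The same description for $-\partial_u^2+\mu^2$, on the diagonal, gives $\sum_lw_{l\mu}/(l(l+1))=1/\mu$. Using this to bound the terms $l\ge3$, we find
\[
-g_1\ge\tfrac4{15}+\tfrac{20}3-\tfrac{48}{25}\cdot\tfrac29>6.5,\qquad g_2\le\tfrac56+\tfrac{12}7\cdot\tfrac{13}{36}<1.46 .
\]
For $\mu\ge2$ the operator is positive, so $g_\mu>0$. For $\mu\ge3$ its potential is at least $(\mu-1)^2$, so $g_\mu\le(2-\sqrt3)^{\mu-1}/(\mu-1)$ and $\sum_{\mu\ge3}\mu^2g_\mu<\frac12$. Hence $\sum_{\mu\ge2}\mu^2g_\mu<-g_1$. It follows that at $y=0$
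\[
P_0<0,\qquad P_\vartheta=0,\qquad0<P_{\vartheta\vartheta}\le-P_0 .
\]

The function $P$ is invariant under rotation of $\xi$. So it has an expansion of the stated form, with $A=\frac73P_{\vartheta\vartheta}$ and $\Delta_\xi P=\kappa^2A+B$. The potential is annihilated by $\Delta+8$ near $\gamma_0$. Averaging this equation over $\gamma_0$ gives $\Delta_\xi P+\frac57A=-8P_0$, that is, $A+B=-8P_0$. Since $A\le\frac73|P_0|$, we get $B>A$.
\end{proof}

\subsection*{Clouds in the well}
For $y_1,\dots,y_\nu\in\C\times\R$ define
\[
W_\nu=\avg_t\Bigl(\frac1{|P_0|}\sum_i(AX_i^2+BY_i^2)-\sum_{i\ne j}\log|\delta_{y_i}(t)-\delta_{y_j}(t)|\Bigr).
\]
This function is proper and bounded below on the set of distinct $\nu$-tuples.

\begin{lemma}[Large clouds are dense]\label{L:cloud}
At a minimum of $W_\nu$ we have $\delta_{y_i}(t)\ne\delta_{y_j}(t)$ for all $t$ and all $i\ne j$. For any sequence of minima with $\nu\to\infty$, the sets $\{y_i/\sqrt\nu\}$ become dense in a neighbourhood of the origin of $\C\times\R$.
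\end{lemma}

\begin{proof}
Perturb $y_i$ by a Gaussian with variance $s^2$ in each component of $\xi$ and $(1-\kappa^2)s^2$ in $c$. For every $t$ this perturbs $\delta_{y_i}(t)$ by an isotropic Gaussian. On average the quadratic term rises by $O(s^2)$. No logarithmic term rises, by superharmonicity. If two curves meet, their term drops by at least $cs$. This proves the first claim.

After rescaling by $\sqrt\nu$, the empirical measures of the minima are tight. Any limit $\varrho$ minimises the corresponding energy of probability measures. (Sample a competitor for the upper bound, and truncate the logarithm for the lower bound.) This energy is the average over $t$ of the planar logarithmic energy of $\delta_\cdot(t)_*\varrho$ in the field $(AX^2+BY^2)/|P_0|$.

The planar problem has a unique minimiser \cite{ST}. Classically, it is the uniform measure on an ellipse whose semi-axes satisfy $Aa_X=Ba_Y$. So $a_X>a_Y$, and we may put $d^2=a_X^2-\kappa^2a_Y^2>0$. Let $\varrho_0$ be the probability measure with density proportional to
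\[
\bigl(1-|\xi|^2/a_Y^2-c^2/d^2\bigr)^{-1/2}
\]
on the solid ellipsoid where this is defined. The density $(1-|v|^2)^{-1/2}$ on the unit ball projects to a constant density on the disc. Hence $\delta_\cdot(t)_*\varrho_0$ is the planar minimiser for every $t$.

It follows that $\varrho$ and $\varrho_0$ have the same image under every $\delta_\cdot(t)$. Thus $\varrho$ has compact support, and the two Fourier transforms agree on a cone with nonempty interior. By analyticity $\varrho=\varrho_0$.
\end{proof}

For each $\nu$ fix a component $U_\nu$ of $\{W_\nu<\min W_\nu+\delta\}$ that contains a minimum. We take $\delta>0$ so small that the curves are disjoint on $\overline U_\nu$.

\section{Dehn surgery and the tree of blocks}\label{S:tree}

\subsection*{Clouds contain surgery links}
From now on $N$ is closed, connected and orientable. A \emph{helix} in $\C\times S^1\subset S^2\times S^1$ is a curve $t\mapsto(\xi+ce^{it},t)$ with $\xi\in\C$ and $c\in\R$. When $c=0$ we call it a fibre.

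\begin{lemma}\label{L:helix}
$N$ is obtained from $S^2\times S^1$ by integral surgery on a link of helices.
\end{lemma}

\begin{proof}
$N$ has an open book with planar pages \cite{Et}. Take the page to be $S^2$ minus small discs with collinear centres. Its mapping class group is generated by the Dehn twists about round circles that enclose consecutive discs. (The standard generators of the pure braid group are products of four such twists and their inverses.) Therefore $N$ is an integral surgery on some fibres together with round circles in distinct slices $\C\times\{t\}$. We may assume that the projected circles are in general position and miss the fibres.

Each projected circle is also the projection of a helix with $c>0$. These helices are disjoint, since the circles are transverse. Over a neighbourhood of the circles there is a diffeomorphism $\Phi$ which preserves each oriented fibre and takes the horizontal circles to the helices. Indeed, at a crossing we need only map one ordered pair of points of $S^1$ to another. We can then extend along the arcs, because the stabiliser of a point in $\mathrm{Diff}^+(S^1)$ is connected.

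Since $\mathrm{Diff}^+(S^1)\simeq S^1$, the map $\Phi$ extends over the complement of finitely many small discs, with degree $\pm1$ around each. Over the boundary of such a disc it sends the meridian to the meridian plus or minus a fibre. So $\Phi$ converts our surgery description into an integral surgery on the helices, the original fibres and one new fibre for each small disc.
\end{proof}

The coordinate $(X/\kappa+iY)e^{it}$ identifies a neighbourhood of $\gamma_0$ with a standard solid torus in $S^2\times S^1$. It turns $\delta_y$ into the helix $\xi+(c/\kappa)e^{it}$. Scaling a link of helices, or perturbing it slightly, preserves its isotopy class. By Lemmas \ref{L:cloud} and \ref{L:helix} we can therefore fix $\nu\ge2$ with the following property:
\begin{equation}\label{E:surgery}
\parbox{0.85\textwidth}{For $(y_i)\in\overline U_\nu$ and large $\Lambda$, $N$ is obtained from $\Sigma_{3,1}$ by a fixed integral surgery on a fixed sublink of $\{\gamma_{y_i/\sqrt\Lambda}\}$.}
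\end{equation}

\subsection*{The tree}
We consider trees whose vertices are blocks and whose edges, called \emph{necks}, have type $A$, $B$ or $C$.

An \emph{$A$-star} is a \emph{centre} $\Sigma_{3,2}$ joined to $n_A$ \emph{petals} $\Sigma_{3,1}$. A \emph{$B$-star} is a centre $\Sph^3$ joined to $n_B$ petals, of which one is $\Sigma_{3,1}$ and the rest are $\Sigma_{2,1}$. The necks of a star are called \emph{strong}. The large numbers $n_A$ and $n_B$ are chosen in Section \ref{S:balance}.

\begin{definition}\label{D:tree}
Start with an $A$-star and call one of its petals the root $R$. Join $R$ by $\nu$ weak necks of type $A$ to copies of $\Sigma_{3,2}$, called leaves. Continue each leaf that belongs to the sublink in \ref{E:surgery} to a tail
\[
\text{leaf},\ A\text{-star},\ \text{leaf},\ A\text{-star},\ \dots,\ \text{leaf},\ A\text{-star},\ B\text{-star}.
\]
In a tail each leaf is joined by a weak neck of type $A$ to a petal of each adjacent $A$-star. One petal of the last $A$-star is identified with the $\Sigma_{3,1}$ petal of the $B$-star, and is called a junction. Each $A$-star uses two different petals for its two connections. Each leaf in a tail is labelled plain or twisted.
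\end{definition}

A \emph{position} $y$ assigns an element $g_{X,e}\in\Sym(X)$ to each block $X$ and each neck $e$ at $X$. The neck is attached along the image $\gamma_e$ of the standard curve under $g_{X,e}$. Once $R$ is placed, a position places all the blocks in $\Sph^7$, each adjacent pair being congruent to a standard pair. The congruences have determinant $\pm1$, so all the blocks are special Legendrian.

Let $\cP$ be the compact set of positions that satisfy the following conditions.
\begin{itemize}
\item[(a)] On a centre, or on a block with one neck, the $g_{X,e}$ lie in the identity component.
\item[(b)] On a leaf with two necks, the first element lies in the identity component. The second lies in the component of $x\mapsto-x$ if the leaf is plain, and of $(x,\phi)\mapsto(-x,-\phi)$ if it is twisted.
\item[(c)] On a petal with $k\in\{1,\nu\}$ weak necks, move the strong neck to $\gamma$ by a symmetry. Then the weak necks lie along $\gamma_{y_i/\sqrt\Lambda}$ for some $(y_i)\in\overline U_k$.
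\item[(d)] On a junction the relative position of the two necks lies in $\overline U_I$.
\end{itemize}

Suppose that the curves in each block are disjoint. The \emph{glued manifold} is formed by deleting a tube around $\gamma_e$ from both blocks at $e$ and identifying the boundary tori. Meridians are matched with meridians, and orbits of $e^{iKt}$ with orbits.

\begin{prop}\label{P:top}
The tails can be chosen, independently of $\Lambda$, $n_A$, $n_B$ and $y\in\cP$, so that the glued manifold is diffeomorphic to $N$.
\end{prop}

\begin{proof}
The complement of a section of $S^2\times S^1$ is a solid torus in which the meridian of the section bounds a disc. So a block $\Sigma_{q,p}$ with only one neck can be ignored. The complement of two disjoint sections is $T^2\times[0,1]$, with the meridians corresponding. A tail is therefore a chain of such products that ends with the complement of an unknot in $\Sph^3$. So it performs an integral surgery on $R$. We must show that every coefficient occurs.

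On the standard type $A$ neck fix an oriented meridian $\mer$, and let $\lon$ be a nearby orbit. This gives a basis $(\mer,\lon)$ on every type $A$ neck. Small circles around two points of $S^2$, oriented in the same way, are opposite in the complement of the points. Using this we express the outgoing basis of a block in terms of the incoming one.

Across a centre the two curves differ by a rotation, and we get $(-\mer,\lon)$. Across a plain leaf, or a petal with a weak neck, they differ by the reflection $x\mapsto-x$, and we get $(\mer,\lon)$. Across a twisted leaf the orientation of $S^2$ is preserved and the slope $j=\frac12$ becomes $-\frac12$. So we get $(-\mer,\lon+\delta\mer)$ for a fixed sign $\delta$.

A leaf together with the next $A$-star thus acts by $(-\mer,\lon)$ or by $(\mer,\lon+\delta\mer)$. Words in these two moves produce $(\mer,\lon+k\mer)$ for every $k\in\Z$. Finally, the junction and the $B$-star form a solid torus whose meridian is $\lon+k_0\mer$. The integer $k_0$ is constant because $\overline U_I$ is connected. Now apply \ref{E:surgery}.
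\end{proof}

\section{Balancing}\label{S:balance}

\subsection*{The energy}
A \emph{charge} $a=(a_e)$ consists of bounded positive functions $a_e\perp\cK$ on the curves $\gamma_e$. The neck at $e$ will have radius comparable to $\sqrt{a_e}$, and the orthogonality says that its torque vanishes to leading order. Let $\sigma_X$ be the measure on $X$ with density $a_e$ on each $\gamma_e\subset X$. It is orthogonal to $\cJ_X$.

If $e$ joins $X^+$ to $X^-$, put
\[
(\cG a)_e=\bigl(G^\tau\sigma_{X^+}+G^\tau\sigma_{X^-}\bigr)\big|_{\gamma_e}-(L+c_e)a_e .
\]
The constant $c_e$ depends only on the type of $e$ and is fixed in Section \ref{S:glue}. The part of $\cG$ that couples any two given necks, equal or not, has norm $O(L)$ on $L^2$ and on $L^\infty$. Define
\begin{equation}\label{E:energy}
\cE(a,y)=\tfrac12\langle a,\cG a\rangle+\sum_e\int_{\gamma_e}\Bigl(\tfrac12a_e^2\log\frac1{a_e}+\tfrac14a_e^2\Bigr).
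\end{equation}
Its critical points in $a$ are the solutions of the \emph{balancing equations}
\begin{equation}\label{E:balance}
a_e\log(1/a_e)+(\cG a)_e\in\cK\qquad\text{for all }e .
\end{equation}
At a solution we have $\cE=\frac14\|a\|^2$, where $\|\cdot\|$ is the $L^2$ norm. The Hessian in $a$ is $\cH=\log(1/a)-1+\cG$, compressed to $\cK^\perp$.

\subsection*{A single star}
Consider one star with $n$ petals in isolation, and let $m\asymp n$ be the total length of its necks. Write its charge as $tb$, where $t>0$ is the \emph{amplitude} and the \emph{shape} $b$ has mean $1$ over all the necks. We always require $\sup b\le4\inf b$. Let $\cQ(b)$ be the $G^\tau$-energy of $b$ in the centre. The energy of the star is
\begin{equation}\label{E:star}
\tfrac12t^2\|b\|^2\bigl(\log(t_*/t)+\tfrac12\bigr),\qquad\text{where}\quad\log t_*=\cQ(b)/\|b\|^2+O(L)
\end{equation}
and $t_*$ does not depend on $t$. Its maximum over $t$ is $\frac14t_*^2\|b\|^2$.

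There is $c_0\asymp1$ such that
\begin{equation}\label{E:Q}
\cQ\ge-c_0m^2-C,\qquad\min\cQ\le-c_0m^2+CnL,
\end{equation}
where the minimum is over shapes and positions. For an $A$-star let $-c_0$ be the least $G^\tau$-energy of an $e^{iKt}$-invariant probability measure on $\{x=\frac12\}$. Then $c_0\asymp1$ by Lemma \ref{L:centre}(ii). The nonconstant parts of the $b_e$ have frequency at least $6$, so they only add energy by Lemma \ref{L:centre}(i).

For a $B$-star the constant mode of $\Sph^3$ contributes $-c_0m^2$, with $c_0=1/(8\pi)$. The harmonics of degree $1$ restrict to elements of $\cK$ on type $B$ curves, so they contribute $O(1)$. All other contributions are nonnegative.

In both cases the upper bound follows by taking $b=1$ and independent random positions.

Let $E(n)$ be the minimum of $\frac14t_*^2\|b\|^2$ over shapes and positions. Since $\|b\|^2\ge m$, we get $\log E(n)=-2c_0m+O(L)$ for $n\le\Lambda^2$. For each kind of star take the least $n$ with $E(n)\le\Lambda\eps^2$. Then $n\asymp\Lambda$.

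Delete a petal of type $A$ or $B$ from a minimiser. As $G^\tau\ge-C$, this raises $\|b\|^2\log t_*$ by at most $Cn$. It also lowers $\|b\|^2$, and $\log t_*<0$. Hence $E(n-1)\le CE(n)$. This fixes $n_A$ and $n_B$, and gives
\begin{equation}\label{E:n}
n\asymp\Lambda,\qquad c\Lambda\eps^2\le E(n)\le\Lambda\eps^2 .
\end{equation}

\subsection*{The whole tree}
Call a charge \emph{admissible} if
\begin{itemize}
\item on each star its shape satisfies $\sup b\le4\inf b$ and its amplitude lies in $[\eps/C_1,C_1\eps]$;
\item on each weak neck $\eps/(C_2\Lambda)\le a_e\le C_2\eps/\Lambda$.
\end{itemize}
Here $C_1$ and then $C_2$ are large constants. The admissible charges form a convex set.

Let $\cF(a,y)$ be the maximum of $\cE$ over all admissible amplitudes, with the shapes, the weak charges and $y$ held fixed. Let $\cF_0$ be the minimum of $\cF$ over admissible $a$ and $y\in\cP$. It is attained, because $G^\tau$ is smooth and the remaining terms of $\cE$ are convex in $a$.

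Let $\cY$ be the set of admissible pairs $(a,y)$ such that
\begin{gather}
\cE(a,y)=\cF(a,y)\le\cF_0+\Lambda^{-3}\eps^2,\label{E:near}\\
\langle a\log(1/a)+\cG a,\ a'-a\rangle\ge0\quad\text{for all admissible }a'.\label{E:VI}
\end{gather}
Let $\cY^\circ\subset\cY$ be the subset where the inequality in \ref{E:near} is strict.

\begin{prop}[Balanced charges]\label{P:balance}
For large $\Lambda$, the set $\cY$ is compact and contains a minimiser of $\cF$. Every $(a,y)\in\cY$ has the following properties.
\begin{itemize}
\item[(i)] The charge $a$ solves \ref{E:balance}, and each derivative of $a$ is $\prec\eps$.
\item[(ii)] The position $y$ is interior to $\cP$. Distinct curves in a block are at distance at least $c\Lambda^{-5}$.
\item[(iii)] $\cH$ is invertible on $\cK^\perp\subset L^2$, with $\|\cH^{-1}\|\le2$.
\end{itemize}
Moreover $\cY^\circ$ is locally the graph of a smooth function $a(y)$ over an open subset of $\cP$.
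\end{prop}

\begin{proof}
We use repeatedly that no change of $(a,y)$ can lower $\cF$ by more than $\Lambda^{-3}\eps^2$.

\emph{Step 1: amplitudes.}
The number of stars and weak necks is bounded, and the two curves in a junction are a fixed distance apart. So $\cE$ is the sum of the energies \ref{E:star} of the stars, plus $O(\eps^2)$.

Replacing a star by a minimiser for $E(n)$ shows that the maximum of \ref{E:star} over admissible $t$ is at most $E(n)+O(\eps^2)$. With \ref{E:n} this gives $t_*\asymp\eps$, with constants independent of $C_1$ once $C_1$ is large. We take $C_1$ so that $t_*$ lies well inside the admissible range.

The derivative of $\cE$ in an amplitude is $t\|b\|^2\log(t_*/t)+O(\eps)$. So $\cE$ has exactly one critical point in the amplitudes. It is a nondegenerate maximum, and $t=t_*(1+O(\Lambda^{-1}))$ there. In particular $\cF$ is differentiable at its minimisers, and a minimiser with the maximising amplitudes lies in $\cY$. From \ref{E:star} we also obtain, on every star,
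\begin{equation}\label{E:Qb}
\cQ(b)\le-c_0m^2+C\Lambda L .
\end{equation}

\emph{Step 2: on the necks of a star, the potential $U=G^\tau b$ in the centre is constant up to $o(\Lambda)$.}

Consider first a $B$-star. By \ref{E:Qb} the harmonics of degree at least $3$ carry $G^\tau$-energy $O(\Lambda L)$. Put $s=\Lambda^{-1/2}$. The Cauchy--Schwarz inequality gives
\[
|G^sb+c_0m|\le C\sqrt{\Lambda L}\,s^{-1/4},\qquad p_{2s}b\le C\Lambda+C\sqrt{\Lambda L}\,s^{-5/4}.
\]
Let $d_e$ be the distance from a given point to $\gamma_e$. Gaussian bounds for the heat kernel give
\[
\int_\tau^sp_ub\,du\le CL\sum_ee^{-d_e^2/5s}\le CLs\,p_{2s}b=o(\Lambda).
\]
By \ref{E:heat}, $U=-c_0m+o(\Lambda)$ everywhere.

Now consider an $A$-star. Let $T$ translate the charges on all its necks by the same amount along the curves. This preserves admissibility and the energy of the star. Let $f$ be the potential on the star of the charges outside it. It is supported on at most two necks, and it is $O(\eps)$ in $C^1$.

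Apply \ref{E:VI} with $a'=Ta$ and with $a'=T^{-1}a$, and add. The difference $Ta-a$ has frequency at least $6$, so Lemma \ref{L:centre}(i) gives
\[
\tfrac12\Lambda\|Ta-a\|^2\le\langle f-Tf,Ta-a\rangle .
\]
Hence the derivative of $b$ is $O(\Lambda^{-1})$ in $L^2$. So each $b_e$ is within $O(\Lambda^{-1})$ of its mean $\bar b_e$, and $U=\bar U+O(L)$ with $\bar U=G^\tau\bar b$.

Moving the neck $e$ from $\vartheta_e$ to $\vartheta$ changes $\cQ$ by $2\bar b_e|\gamma_e|(\bar U(\vartheta)-\bar U(\vartheta_e))+O(L)$. It changes no other term of $\cE$. Therefore $\bar U(\vartheta_e)=\min\bar U+O(L)$ for every $e$.

\emph{Step 3: the constraints on $a$ are inactive.}
Freeze $f=\cG a$. On a star $f=\text{const}+o(\Lambda\eps)$ by Step 2. On a weak neck $f=P_0t+o(\eps)$, where $t$ is the amplitude of the star to whose petal the neck is attached.

By \ref{E:VI}, $a$ minimises the strictly convex functional
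\[
a'\mapsto\sum_e\int_{\gamma_e}\bigl(\tfrac12a'^2\log(1/a')+\tfrac14a'^2+fa'\bigr)
\]
among admissible charges with the same amplitudes. The projection onto $\cK^\perp$ is bounded on $L^\infty$ and fixes constants. Also $\log(1/a')=\Lambda+O(\log\Lambda)$. So a contraction in $L^\infty$ solves the Euler--Lagrange equation of this functional with only the amplitudes constrained. The solution equals $t(1+o(1))$ on each star and $|P_0|t\Lambda^{-1}(1+o(1))$ on each weak neck.

For large $C_2$ this solution is admissible, so it equals $a$. Thus $a$ is interior to the admissible set, and \ref{E:VI} gives \ref{E:balance}.

\emph{Step 4: positions.}
Vary the position in one junction. By Step 3, $\cE$ changes by the change in $tt'I$, up to $o(\eps^2)$, where $t$ and $t'$ are the two amplitudes. So the position is not on $\partial U_I$.

Vary instead $(y_i)\in\overline U_k$ on one petal. By Step 3 and Lemma \ref{L:well}, $\cE$ changes by the change in
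\[
\tfrac12|\gamma|\,(P_0t/\Lambda)^2\,W_k,
\]
up to $o(\eps^2\Lambda^{-2})$. Three facts control the error.
\begin{itemize}
\item For constant density on $\gamma$, the part of the potential on $\gamma_y$ that is linear in $y$ has frequency $1$. It is therefore orthogonal to the weak charges.
\item The strong charge is constant up to $O(\eps/\Lambda)$, by Step 2.
\item For two configurations in $\overline U_k$, the kernels that couple two weak necks differ by $O(1)$ in $L^1$.
\end{itemize}
So $(y_i)\notin\partial U_k$.

In the centre of a $B$-star, \ref{E:gain} with $s=\Lambda^{-4}$ shows that the curves are at least $\Lambda^{-2}$ apart.

In the centre of an $A$-star the curves are parallel geodesics of a flat torus, of transverse width $D$ say. Consider two of them at transverse separation $d\in[0,D)$. By the local expansion of $G^\tau$, the $d$-derivative of their contribution to $\cQ$ is at most
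\[
-\frac{cd}{d^2+\tau}+\frac C{D-d}+CL .
\]
Cut the torus along a gap of width at least $D/n$, and order the curves linearly. Suppose two consecutive curves are within $\Lambda^{-5}$. Shift the second one, and all later ones, by $\Lambda^{-4}$. This changes $\cQ$ by at most $-c\log\Lambda+Cn^2\Lambda^{-3}$, which is impossible. This proves (ii).

\emph{Step 5: smoothness.}
The function $a\mapsto a\log(1/a)-(L+c_e)a$ is smoothly invertible on the admissible range, so $a$ is smooth. Now differentiate \ref{E:balance}. The self-interaction of a neck commutes with differentiation and has norm $O(L)=o(\Lambda)$. By (ii) the potential of the other necks has all derivatives $\prec\eps$. Induction on the order gives (i), and with it the compactness of $\cY$.

\emph{Step 6: the Hessian.}
We claim that $\cH\ge\Lambda/2$ on variations with zero total charge on each star. It suffices to show that $\cQ\ge-o(\Lambda)\|\cdot\|^2$ on such variations. For a $B$-star, and for the nonconstant frequencies of an $A$-star, this follows as in the proof of \ref{E:Q}.

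It remains to treat vectors $(f_e)$ of constants on an $A$-star with $\sum f_e=0$. Suppose that $\cQ$, restricted to these vectors, has a unit eigenvector $f$ with eigenvalue $-\lambda\le-\delta\Lambda$, for a fixed $\delta>0$. The entries of $\cQ$ are $O(L)$, so $\max|f_e|\le CL/(\delta\sqrt\Lambda)$.

Put $s=1/(4\max|f_e|)$, so that $\bar b\pm sf\ge0$. By the definition of $c_0$ we have $\cQ(\bar b\pm sf)\ge-c_0m^2$. Add the two inequalities and use \ref{E:Qb}. This gives $s^2\lambda\le C\Lambda L$, so $\lambda\le CL^3/\delta^2$. This is a contradiction, and the claim is proved.

On the other hand \ref{E:balance} gives $\cH a=-a$. Each star has $\|a\|^2\asymp\Lambda\eps^2$, and its interaction with the rest of the tree is $O(\eps^2)$. So $\cH\le-\frac12$ on the span of the restrictions of $a$ to the stars. The dimension of this span equals the codimension of the space in the claim, so (iii) follows from the min-max principle.

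The last assertion follows from (iii), the implicit function theorem and the uniqueness in Step 1.
\end{proof}

\section{The gluing construction}\label{S:glue}

Fix $(a,y)\in\cY$. Every choice below is made continuously on $\cY$ and smoothly on $\cY^\circ$. We regard the tree as rooted at $R$. Its depth does not depend on $\Lambda$.

\subsection*{The model neck}
Let $s$ be arclength on $\gamma_e$. The Hermitian complement of $\gamma_e$ and $\dot\gamma_e$ is a copy of $\C^2$. The blocks $X^\pm$ determine two transverse SL planes in it. After hyperk\"ahler rotation the SL planes of $\C^2$ become the complex lines.

Choose coordinates $z_\pm$ that are linear for the rotated structure, with these two lines as axes and with unit coordinate vectors. We can arrange that $\omega=\varsigma\Real(dz_+\wedge dz_-)$ for a constant $\varsigma>0$. They extend to coordinates $(s,h,u,z_+,z_-)$ near $\gamma_e$ in which $e^{iKt}$ translates $s$, and
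\[
\eta=du-h\,ds-\tfrac\varsigma2\Real(z_-dz_+-z_+dz_-),\qquad X^\pm=\{z_\mp=h=u=0\}.
\]
To see this, reduce locally by the Reeb flow and by $e^{iKt}$. Then apply Darboux's theorem for a pair of transverse Lagrangians.

For functions $a(s)>0$ and $u_0(s)$, the equations
\begin{equation}\label{E:neck}
\varsigma z_+z_-=-a,\qquad u=u_0+\frac a2\log\Bigl|\frac{z_-}{z_+}\Bigr|,\qquad h=u_0'+\frac{a'}2\log\Bigl|\frac{z_-}{z_+}\Bigr|
\end{equation}
define a Legendrian. Over $X^\pm\setminus\gamma_e$ it is the $1$-jet graph of
\[
u\mp\frac a2=\pm a\log\frac1{|z_\pm|}+u_0\pm\frac a2\Bigl(\log\frac a\varsigma-1\Bigr).
\]

\subsection*{The approximate solution}
The blocks $\Sigma_{3,2}$ and $\Sph^3$ always occur as $X^+$, and the other two always as $X^-$. With the corresponding sign put
\[
V_X=\pm G\sigma_X+J_X+j_X,
\]
where $J_X\in\cJ_X$ and $j_X$ is smooth. Near $\gamma_e$ we have $V_{X^\pm}=\pm a_e\log(1/|z_\pm|)+R^\pm(s)+o(1)$. These expansions agree with those of \ref{E:neck}, for $u_0=\frac12(R^++R^-)$, exactly when
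\begin{equation}\label{E:match}
R^+-R^-=a_e\bigl(\log(a_e/\varsigma)-1\bigr).
\end{equation}

On $\gamma_e$, the function $G^\tau\sigma_X$ equals the regular part of $G\sigma_X$ plus $(\frac12L+\text{const})a_e$. The error and its derivatives are $\prec\eps\tau^{1/4}$, by Proposition \ref{P:balance}. We now fix $c_e$ so that, up to this error, \ref{E:balance} is \ref{E:match} modulo $\cK$.

Working outwards from the root, use Lemma \ref{L:jacobi} to choose $J_X\prec\eps$ cancelling the $\cK$ components. Then remove the remaining error with $j_X$. Now \ref{E:match} holds exactly. Also $F=(\Delta+8)j_X$ is $\eps$ times a negligible function, in every $C^k$.

Take disjoint tubes of radius $r_0=\Lambda^{-C}$ around the curves. Let $\rho=(|z_+|^2+|z_-|^2)^{1/2}$ in the tubes, extended smoothly outside them with $\rho\asymp r_0$. Define a closed immersed Legendrian $M$ to be \ref{E:neck} where $\rho\le\eps^{2/5}$, and the graph of $V_X$ where $\rho\ge2\eps^{2/5}$. In between, interpolate the two graphing functions. By Proposition \ref{P:top}, $M$ is diffeomorphic to $N$.

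From now on pointwise estimates include derivatives scaled by $\rho$. On $M$ we have $\eps\prec\rho^2$, and the second fundamental form is $\prec\rho^{-1}$. We claim that
\begin{equation}\label{E:error}
\theta_M-F\prec\eps^{6/5}\rho^{-2}.
\end{equation}
There are three regions to check.
\begin{itemize}
\item In the inner region each tangent plane is within $\Lambda^C\rho$ of the sum of $\R\dot\gamma_e$ and an SL plane of $\C^2$. So $\theta_M\prec\rho\le\eps^{6/5}\rho^{-2}$.
\item In the outer region the nonlinear terms are $\prec\eps^2\rho^{-4}\le\eps^{6/5}\rho^{-2}$.
\item In the transition region the two graphing functions differ by $\prec\eps\rho^{1/2}+\eps^2\rho^{-2}\prec\eps^{6/5}$. The second term accounts for the change of chart.
\end{itemize}

\subsection*{The linearised equation}
For $X\ne R$ let $\cJ_X^0\subset\cJ_X$ consist of the Jacobi fields that vanish on the neck leading towards the root. Let $\cJ_R^0=\cJ_R$. Let $\chi_X$ be a cutoff which vanishes on the tubes and equals $1$ outside the tubes of twice the radius. Put $\Psi=\bigoplus_X\chi_X\cJ^0_X$, regarded as a space of functions on $M$.

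Let $\|w\|_2$ be the $\rho$-scaled $C^{2,1/2}$ norm of $w$. Let $\|f\|_0$ be the $\rho$-scaled $C^{0,1/2}$ norm of $\rho^2f$.

\begin{lemma}\label{L:linear}
For every $f$ there are unique $w\perp\Psi$ and $\psi\in\Psi$ with $(\Delta_M+8)w=f+\psi$. They satisfy $\|w\|_2+\sup|\psi|\prec\|f\|_0$.
\end{lemma}

\begin{proof}
The problem has index zero. So it suffices, for $\|f\|_0=1$, to construct linearly a solution with the stated bound up to an error of norm at most $\frac12$.

\emph{The tubes.} In a tube let $\ell=\log|z_+|$ on the $X^+$ side and $\ell=\log(a_e/\varsigma|z_-|)$ on the $X^-$ side. These agree on \ref{E:neck}. The slices of \ref{E:neck} are holomorphic curves, on which $\ell$ is harmonic. Estimating as in \ref{E:error} gives
\[
|\ell|\le C\Lambda,\qquad|\nabla\ell|\asymp\rho^{-1},\qquad\Delta_M\ell\prec\rho^{-1}+\eps^{1/5}\rho^{-2}.
\]
If the exponent in $r_0$ is large, it follows that $\Delta_M\ell^2\ge c\rho^{-2}$.

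Solve $\Delta_Mw_1=f$ in the tubes with zero boundary values. The barrier $\ell^2$ and the Schauder estimates give $\|w_1\|_2\prec1$. Cut $w_1$ off near the boundary. The remainder $f-(\Delta_M+8)w_1$ is then $\prec1$ with no weight.

For large $C'$, the part of this remainder in $\{\rho\le2\Lambda^{-C'}\}$ has $\|\cdot\|_0$ norm at most $\frac14$, and we discard it. What is left is a function $g\prec1$ on the blocks which vanishes for $\rho\le\Lambda^{-C'}$.

\emph{The blocks.} We seek densities $b_e$ on the curves and functions $W_X$ with
\[
(\Delta+8)W_X=g+\psi\mp2\pi\sum_eb_e\delta_{\gamma_e}.
\]
This is solvable when the right-hand side is orthogonal to $\cJ_X$. We arrange this by working inwards towards the root. On each block, first choose the component of $\psi$ to get orthogonality to $\cJ_X^0$. Then, if $X\ne R$, choose the $\cK$ component of $b_e$ on the neck leading towards the root.

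Next we impose on the regular parts of the $W_X$ the linearisation of \ref{E:match},
\[
R^+-R^-=b_e\log(a_e/\varsigma).
\]
Up to a negligible error, the $\cK^\perp$ component of this condition prescribes $\cH$ applied to the $\cK^\perp$ component of $b$. We solve it by Proposition \ref{P:balance}(iii). The argument of Step 5 there shows that all derivatives of $b$ are $\prec1$. Finally we work outwards from the root, adding an element of $\cJ_X$ to each $W_X$. This meets the $\cK$ component of the condition and gives orthogonality to $\Psi$.

Near the waist $|z_+|=|z_-|$, both $W_{X^\pm}$ now equal $R^+-b_e\ell$ up to negligible terms. Patch them there. By the estimate for $\Delta_M\ell$, and by comparison of $\Delta_M$ with $\Delta_X$ in the outer region, the resulting function $W$ makes $\|(\Delta_M+8)W-g-\psi\|_0$ negligible. So $w=w_1+W$ is the required approximate solution.
\end{proof}

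We now solve
\begin{equation}\label{E:nonlinear}
\Imag\Upsilon|_{M_w}=\psi\,dv_M,\qquad w\perp\Psi,\quad\psi\in\Psi .
\end{equation}
By \ref{E:error}, $\|\theta_M\|_0/\eps$ is negligible. The linearisation at $w=0$ differs negligibly from $\Delta_M+8$. Rescaling by $\rho$ shows that the quadratic terms have norm $\prec\eps^{-1}\|w\|_2^2$, with the corresponding Lipschitz bound.

By Lemma \ref{L:linear} and the contraction principle, \ref{E:nonlinear} has a unique small solution, and $\|w\|_2/\eps$ is negligible. The solution depends continuously on $(a,y)\in\cY$, and smoothly on $\cY^\circ$.

\subsection*{The action}
It remains to find a point of $\cY$ at which $\psi=0$. Let $S_0$ be the total volume of the blocks. It does not depend on $(a,y)$.

\begin{lemma}\label{L:action}
$\eps^{-2}\bigl(S_0-S(M_w)-16\pi\cE(a,y)\bigr)$ is negligible, uniformly on $\cY$.
\end{lemma}

\begin{proof}
By \ref{E:dS} we may replace $M_w$ by $M$, since $\int_M\rho^{-2}\prec1$.

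On each block $X^+$ choose a smooth function $k\prec\eps$ that equals $a_e$ on each $\gamma_e$. Put $k=0$ on the blocks $X^-$. For $0<\lambda\le1$, the charge $\lambda a$ and the functions
\[
V_\lambda=\lambda V+(\lambda\log\lambda)k
\]
satisfy \ref{E:match}. Let $M^\lambda$ be built from them, with $\lambda\eps$ in place of $\eps$. Then \ref{E:error} holds for $M^\lambda$ up to powers of $1+|\log\lambda|$, with $F$ replaced by
\[
F_\lambda=\lambda F+(\lambda\log\lambda)(\Delta+8)k .
\]
As $\lambda\to0$, the current $M^\lambda$ tends to the sum of the blocks, so $S(M^\lambda)\to S_0$.

The Hamiltonian of this family is $\prec\eps(1+|\log\lambda|)$. On the outer region it equals $\partial_\lambda V_\lambda$. So \ref{E:dS} gives, up to $\eps^2$ times a negligible error,
\[
S(M)-S_0=-8\int_0^1\!\sum_X\int_X\bigl(V+(\lambda\log\lambda)'k\bigr)(\lambda\log\lambda)(\Delta+8)k\,d\lambda .
\]
The term quadratic in $k$ is a total derivative in $\lambda$ and integrates to zero. For the other term we have $\int_0^1\lambda\log\lambda\,d\lambda=-\frac14$. Also $\sum_X\int_XV(\Delta+8)k=-2\pi\|a\|^2$, up to the same error. Hence, to this accuracy, $S(M)-S_0=-4\pi\|a\|^2=-16\pi\cE$.
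\end{proof}

\begin{proof}[Proof of Theorem A]
A special Legendrian is oriented by $\Real\Upsilon$, so orientability is necessary.

Conversely, let $N$ be orientable and let $\Lambda$ be large. Minimise $S_0-S(M_w)$ over the compact set $\cY$. By Lemma \ref{L:action} the minimum lies in $\cY^\circ$. By Proposition \ref{P:balance} it is therefore a critical point with respect to all variations of $y$. The action is also invariant under $\mathrm{SU}(4)$. By \ref{E:dS} and \ref{E:nonlinear},
\[
\int_Mv\psi\,dv_M=0
\]
for the Hamiltonian $v$ of each of these variations.

Let $X\ne R$ have parent $X'$, and vary $g_{X',e}$ on the neck that joins them. This moves $X$ and its descendants rigidly, by an element of the Lie algebra of $\Sym(X')$. Let $h$ be the Hamiltonian of that element. By Lemma \ref{L:jacobi}, $h|_X$ can be any element of $\cJ_X^0$. For $X=R$ we use $\mathfrak{su}(4)$ instead.

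Proposition \ref{P:balance}(iii) gives $\dot a\prec\eps$. So on the support of $\Psi$ we have $v=h+\dot w$ on the moving blocks and $v=\dot w$ on the others, up to an error $\prec\eps$. Differentiating the condition $w\perp\Psi$ gives $\int\dot w\psi\prec\eps\sup|\psi|$. Therefore the integral of $h\psi$ over $X$ and its descendants is $\prec\eps\sup|\psi|$.

Induction inwards towards the root now gives $\sup|\psi|\prec\eps\sup|\psi|$. Hence $\psi=0$, and $M_w$ is special Legendrian. It is real analytic by elliptic regularity, and it is diffeomorphic to $N$. Its volume is $\asymp\Lambda$, which is arbitrarily large.

Finally, identify two points of $M_w$ when the immersion has the same image germ at both. By analyticity the quotient map is a covering. If the covering is trivial, the immersion is injective outside a null set.

Take a point on the waist of a weak neck of $R$. The second fundamental form has size $\asymp(\Lambda/\eps)^{1/2}$ there, and it reaches this size only on weak necks. Only on $R$ does one weak neck lie within intrinsic distance $o(1)$ of another. So any point identified with the given one also lies on a weak neck of $R$. These necks are embedded and mutually disjoint, so the covering is trivial.
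\end{proof}

\begin{proof}[Proof of Theorem B]
Special Legendrians in $\Sph^7$ are minimal, and they are associative \cite{Lo}. The Hopf projection takes them to minimal Lagrangian immersions into $\mathbb{CP}^3$. This proves (i).

Suppose that closed manifolds $\Sigma_1$ and $\Sigma_2$ admit special Legendrian immersions into $\Sph^{2p-1}$ and $\Sph^{2q-1}$, where $\Sigma_1$ may be a point. The closed twisted product construction of \cite[\S3 and \S10]{HK3} gives a special Legendrian immersion of $S^1\times\Sigma_1\times\Sigma_2$ into $\Sph^{2p+2q-1}$. Applying it repeatedly to the immersions of Theorem A proves (ii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BOS} A. Bhattacharya, G. Orriols and A. Skorobogatova, \emph{Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs}, arXiv:2608.27324.
\bibitem{CM} E. Carberry and I. McIntosh, \emph{Minimal Lagrangian 2-tori in $\mathbb{CP}^2$ come in real families of every dimension}, J. London Math. Soc. \textbf{69} (2004).
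\bibitem{CS} J. A. Carrillo and R. Shu, \emph{Minimizers of 3D anisotropic interaction energies}, Adv. Calc. Var. \textbf{17} (2024).
\bibitem{CLU} I. Castro, H. Li and F. Urbano, \emph{Hamiltonian-minimal Lagrangian submanifolds in complex space forms}, Pacific J. Math. \textbf{227} (2006).
\bibitem{ChS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.
\bibitem{Et} J. Etnyre, \emph{Planar open book decompositions and contact structures}, Int. Math. Res. Not. (2004), no. 79.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982).
\bibitem{Ha} M. Haskins, \emph{Special Lagrangian cones}, Amer. J. Math. \textbf{126} (2004).
\bibitem{HK1} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007).
\bibitem{HK2} M. Haskins and N. Kapouleas, \emph{Gluing constructions of special Lagrangian cones}, Handbook of geometric analysis, No. 1, Int. Press, 2008.
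\bibitem{HK3} M. Haskins and N. Kapouleas, \emph{Twisted products and $SO(p)\times SO(q)$-invariant special Lagrangian cones}, arXiv:1005.1419.
\bibitem{HOP} S. Heller, C. Ouyang and F. Pedit, \emph{Embedded special Legendrian surfaces in $\Sph^5$}, arXiv:2604.21521.
\bibitem{J1} D. Joyce, \emph{Special Lagrangian $m$-folds in $\C^m$ with symmetries}, Duke Math. J. \textbf{115} (2002).
\bibitem{J2} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V}, J. Differential Geom. \textbf{63} (2003).
\bibitem{Ka} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. \textbf{106} (2017).
\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. \textbf{132} (2010).
\bibitem{La} G. Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989).
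\bibitem{Ls} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).
\bibitem{Lo} J. D. Lotay, \emph{Associative submanifolds of the 7-sphere}, Proc. London Math. Soc. \textbf{105} (2012).
\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.
\bibitem{So} J. P. Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. \textbf{357} (2013).
\bibitem{Tu} V. Turaev, \emph{Shadow links and face models of statistical mechanics}, J. Differential Geom. \textbf{36} (1992).
\end{thebibliography}
\end{document}
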